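\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{qn}{Question}
\newtheorem{rem}[thm]{Remark}

\title{Covering construction of non-smoothable orientable surface-links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed, orientable, locally flat surface-links in $S^4$ which are not isotopic to smooth ones. The non-smoothable surfaces in $S^4$ found earlier by Conway and Galvin are non-orientable. Every component of our links is unknotted, and their exteriors admit no smooth structure. There are examples with arbitrarily many components all of whose proper sublinks can be smoothed. The obstruction is Taubes' diagonalization theorem, applied to an infinite cover branched along an unknotted component.
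\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the difference between locally flat and smooth surface-links in the $4$-sphere.

A locally flat surface in a smooth $4$-manifold need not be isotopic to a smooth surface. The first examples, due to Kuga \cite{kuga} and Rudolph \cite{rudolph}, lie in $S^2\times S^2$ and in $\mathbb{CP}^2$, and their genus is too small for a smooth surface in the same homology class. No argument of this kind is available in $S^4$. Question 4.32 of the K3 problem list \cite{k3} asks whether $S^4$ contains a closed locally flat surface which is not isotopic to a smooth one. Conway and Galvin \cite{conwaygalvin} recently showed that it does. Their surfaces are non-orientable, and this leads to the following question: does $S^4$ contain an orientable example?

There is a reason why the orientable case is different. One would like to recognize a non-smoothable object by finding a definite, non-diagonalizable intersection form on one of its finite covers, as Friedl, Hambleton, Melvin and Teichner \cite{fhmt} did for $4$-manifolds with infinite cyclic fundamental group. But an orientable surface in $S^4$ has trivial normal bundle, so its cyclic branched covers have signature zero. Their intersection forms are never definite unless they vanish.

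For a link, however, a cover contains more information than its intersection form, since it also contains the lifts of the other components. This is the principle of covering link calculus \cite{cochranorr,chakim}. Jung, Kang and Kim \cite{jkk} used it for surface-links in their work on doubly slice links. They hide a knot in a link by a Brunnian pattern, and they recover it by taking the double cover of $S^4$ branched along an unknotted component of genus $g$, which is $\sharp^g(S^2\times S^2)$, and keeping just one lift of the other component. We apply this idea to the smoothing problem, with infinitely many such double covers in a row.

We call a pair $(M,L)$ \emph{smoothable} if $M$ has a smooth structure in which $L$ is a smooth submanifold. A surface-link in $S^4$ which is isotopic to a smooth one certainly gives a smoothable pair. Our main result is the following.

\begin{thm}\label{mainthm1}
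There is a closed, oriented, locally flat surface-link $L\subset S^4$ with eleven components, each of them unknotted, such that $(S^4,L)$ is not smoothable. In particular, $L$ is not isotopic to a smooth surface-link, and its exterior admits no smooth structure.
\end{thm}

As far as we know, no orientable example, connected or not, was known before. Our links are not connected, and the question remains open for connected orientable surfaces.

The failure of smoothability in our examples is a Brunnian phenomenon. Theorem \ref{mainthm1} is the case $n=2$ of the next theorem. For Brunnian surface-links in $B^4$ which are smooth but exotic, see \cite{hkkmps}.

\begin{thm}\label{mainthm2}
For every $n\ge2$, there is a closed, oriented, locally flat surface-link $L_n=F\cup O_1\cup\cdots\cup O_n$ in $S^4$ with the following properties.
\begin{enumerate}
\item The sublink $F$ has nine components and is isotopic to a smooth surface-link with smoothly unknotted components. The sublink $O_1\cup\cdots\cup O_n$ is a trivial link of $2$-spheres.
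\item For every $j$, the sublink $L_n-O_j$ is the split union of $F$ and a trivial link of $2$-spheres. In particular, it is isotopic to a smooth surface-link.
\item The pair $(S^4,L_n)$ is not smoothable.
\end{enumerate}
\end{thm}

\begin{cor}\label{maincor}
There are oriented surface-links in $S^4$, with arbitrarily many components, which are not isotopic to smooth ones although all of their proper sublinks are.
\end{cor}

The spheres $O_j$ only serve to produce copies of $S^1\times S^3$. The main step is the following theorem, where a regular self-sum is a connected sum of a pair with itself; see Definition \ref{defselfsum}.

\begin{thm}\label{mainthm3}
For some $m$, there is a nine-component oriented surface-link $F$ in $M=\sharp^m(S^1\times S^3)$ such that neither $(M,F)$ nor any pair obtained from it by regular self-sums is smoothable.
\end{thm}

Our examples come from an infinite swindle. By Freedman's theorem, the double cover of $S^4$ along an unknotted surface of genus eight is homeomorphic to $P\sharp\overline P$, where $P$ is the $E_8$-manifold. In an infinite chain of such covers, each $\overline P$ can be cancelled against the next $P$ by surgery on eight locally flat spheres, and the first $P$ is left over. We arrange that these spheres, with some handles added, are lifts of the other eight components of $F$. If $F$ were smooth, we would obtain a smooth manifold with a periodic end and intersection form $E_8$, contradicting a theorem of Taubes \cite{taubes}.

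\section{Motivating Example}\label{secmotivating}

Throughout the paper, manifolds are oriented, submanifolds are locally flat, and isotopies are ambient and topological unless we say otherwise. A surface-link is a closed oriented surface, possibly disconnected, in a $4$-manifold. We use the following results from \cite{fq} without further mention.
\begin{itemize}
\item Surfaces have tubular neighborhoods, which are unique up to isotopy, and transversality holds for submanifolds and for maps \cite[Chapter 9]{fq}.
\item The annulus theorem holds, and homotopic embeddings of a finite graph are isotopic \cite[Chapter 8]{fq}.
\item Every even unimodular form is the intersection form of a closed simply connected $4$-manifold, unique up to homeomorphism \cite{freedman}, \cite[Chapter 10]{fq}.
\item A closed oriented $4$-manifold with $\pi_1\cong\mathbb Z$ and Euler characteristic zero is homeomorphic to $S^1\times S^3$ \cite[Chapter 10]{fq}.
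\end{itemize}
We also use that every homeomorphism of $3$-manifolds is isotopic to a diffeomorphism. We write $P$ for the closed simply connected $4$-manifold with intersection form $E_8$. Thus $P\sharp\overline P$ is homeomorphic to $\sharp^8(S^2\times S^2)$.

\begin{defn}
Let $Y^\infty$ be a connected manifold on which $\mathbb Z=\langle\sigma\rangle$ acts freely, properly and cocompactly, and choose $h:Y^\infty\to\mathbb R$ with $h\circ\sigma=h+1$. We say that $Y$ has its \emph{end modelled on} $Y^\infty$ if the complement of a compact subset of $Y$ is identified with $\{h>c\}$ for some $c$. A smooth structure on $Y$, or any other structure, is \emph{eventually periodic} if it agrees outside a compact set with a $\sigma$-invariant one on $Y^\infty$. We use the same terms for graphs.
\end{defn}

The only input from gauge theory is the following special case of \cite[Theorem 1.4]{taubes}.

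\begin{thm}[Taubes]\label{taubes}
Let $Z$ be a smooth simply connected $4$-manifold whose end is smoothly modelled on the universal cover of a smooth manifold homeomorphic to $S^1\times S^3$. If $H_2(Z;\mathbb Z)$ is finitely generated and its intersection form is unimodular and definite, then this form is diagonalizable over $\mathbb Z$.
\end{thm}

We need to allow extra copies of $S^1\times S^3$ in $Z$. Suppose that a closed $4$-manifold is placed at each vertex of a connected, locally finite graph $\Gamma$. Performing one connected sum for each edge gives a $4$-manifold, which we call the \emph{graph sum}. The $3$-sphere along which the sum for an edge is made is the \emph{neck} of that edge.

\begin{lem}\label{graphlemma}
Let $\Gamma^\infty$ be a connected graph with a free cocompact action of $\mathbb Z$ and an invariant spanning tree $T^\infty$. Let $\Gamma$ be a locally finite graph with a spanning tree $T$, such that the end of $(\Gamma,T)$ is modelled on $(\Gamma^\infty,T^\infty)$. Let $Z^\infty$ be the graph sum over $\Gamma^\infty$ with $S^4$ at every vertex, and let $Z$ be the graph sum over $\Gamma$ with $P$ at one vertex and $S^4$ at all the others. Then $Z$ has no eventually periodic smooth structure.
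\end{lem}

\begin{proof}
Suppose that it has one. We have $\pi_1(Z)\cong\pi_1(\Gamma)$ and $H_2(Z)\cong H_2(P)$. Each edge $e$ outside $T$ determines a cycle in $T\cup e$, and these cycles give a free basis of $\pi_1(Z)$. For all but finitely many $e$, the cycle is the same as the corresponding cycle in $T^\infty\cup e$. We can therefore represent the cycles by a locally finite, eventually periodic family of disjoint smooth framed loops $\gamma_e$; the periodic ones are chosen in the compact quotient $Z^\infty/\mathbb Z$ and lifted.

Let $Z'$ be the result of surgery on all the $\gamma_e$. It is smooth and simply connected. The neck of $e$ has intersection number $\pm1$ with $\gamma_e$ and $0$ with the other loops. So the sphere linking $\gamma_e$ is null-homologous in the complement of the loops. Since the loops are also linearly independent in $H_1(Z)$, the Mayer--Vietoris sequence shows that the surgeries change neither $H_2$ nor the intersection form.

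Let $b$ be the number of orbits of edges outside $T^\infty$. The graph $T^\infty/\mathbb Z$ has fundamental group $\mathbb Z$, so $Z^\infty/\mathbb Z$ has Euler characteristic $-2b$. Surgery on the $b$ loops in $Z^\infty/\mathbb Z$ gives a smooth manifold $Q$ with $\pi_1(Q)\cong\mathbb Z$ and $\chi(Q)=0$. Hence $Q$ is homeomorphic to $S^1\times S^3$. The end of $Z'$ is modelled on the universal cover of $Q$, and the intersection form of $Z'$ is $E_8$. This contradicts Theorem \ref{taubes}.
\end{proof}

\begin{exmp}\label{swindle}
Consider an infinite chain of copies of $\sharp^8(S^2\times S^2)$, and write it in two ways:
\[
(P\sharp\overline P)\,\sharp\,(P\sharp\overline P)\,\sharp\,(P\sharp\overline P)\,\sharp\cdots\;=\;P\,\sharp\,(\overline P\sharp P)\,\sharp\,(\overline P\sharp P)\,\sharp\cdots.
\]
Each bracket on the right is again homeomorphic to $\sharp^8(S^2\times S^2)$, so it contains eight disjoint spheres on which surgery gives $S^4$. Choose these spheres periodically. Surgery on all of them gives a manifold of the kind excluded by Lemma \ref{graphlemma}. So there is no eventually periodic smooth structure on the chain for which the spheres are smooth.
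\end{exmp}

A smooth structure lifted from a compact base to a periodic cover is automatically periodic. This suggests the following question.

\begin{qn}
Can the spheres in Example \ref{swindle} be realized as lifts of the components of a surface-link?
\end{qn}

The chain is easily realized as a branched cover. The difficulty is that the spheres do not project to embedded surfaces, because they meet the branch locus and they meet other lifts of their own images. We will remove these intersections by adding handles to the surfaces and to the ambient manifold at the same time.

\section{Self-sums and stabilizations}\label{secselfsum}

In this section, we define this way of adding handles and show that its effect on a sphere can be undone by a suitable filling. We then compare it with ordinary stabilization in $S^4$.

\begin{defn}\label{defselfsum}
Let $L$ be an oriented surface, possibly with isolated singular points, in a connected $4$-manifold $M$. Let $B$ and $B'$ be disjoint $4$-balls whose boundaries meet $L$ in links. Let $f:\partial B\to\partial B'$ be an orientation-reversing homeomorphism which takes $L\cap\partial B$ to $L\cap\partial B'$ and reverses the orientations of these links. The \emph{self-sum} of $(M,L)$ is the pair obtained by deleting the interiors of $B$ and $B'$ and gluing by $f$. It is \emph{regular} if both balls are disjoint from $L$, or if both meet $L$ in unknotted disks which lie in the same component of $L$.
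\end{defn}

The new ambient manifold is $M\sharp(S^1\times S^3)$. If the only singular points in $B$ and $B'$ are their centers, then both of them disappear.

\begin{lem}\label{filling}
Let $A\subset Y$ be a $2$-sphere with trivial normal bundle. Let $(Y',A')$ be obtained from $(Y,A)$ by finitely many regular self-sums at balls which meet $A$. Then there is a compact $3$-manifold $N$ such that gluing $S^1\times N$ to the exterior of $A'$, by a suitable homeomorphism, gives the result of surgery on $A\subset Y$.
\end{lem}

\begin{proof}
Let $A\times D^2$ be a tubular neighborhood of $A$, with exterior $E$. We may assume that each pair of balls has the form $d\times D^2$ and $d'\times D^2$, for disks $d,d'\subset A$, and that the gluing map is induced by $r\times\mathrm{id}$ for an orientation-reversing homeomorphism $r:d\to d'$. Then the exterior of $A'$ is obtained from $E$ by identifying $d\times S^1$ with $d'\times S^1$ for each pair. Equivalently, it is obtained by attaching the product of $S^1$ and a $3$-dimensional $1$-handle with feet $d$ and $d'$.

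Identify $A$ with $\partial B^3$, embed these $1$-handles disjointly in $B^3$, and let $N$ be the closure of their complement. The union of the exterior of $A'$ with $S^1\times N$ is then $E\cup(S^1\times B^3)$.
\end{proof}

A \emph{stabilization} of a surface-link is the result of ambient surgery on a $3$-dimensional $1$-handle. As in \cite{jkk}, we require that both feet lie on the same component and that orientations are respected. A stabilization is determined up to isotopy by the core arc of the handle \cite{boyle}. By a \emph{handlebody} $H$ we mean a boundary connected sum of copies of $S^1\times B^3$, and we write $DH$ for its double.

\begin{lem}\label{tubeoverhandle}
Let $H\subset S^4$ be a smoothly embedded handlebody, and let $F$ be a surface-link in its interior. Let $F^+$ be a stabilization of $F$ in $S^4$. After an isotopy of $F^+$, there is a handlebody $H^+\subset S^4$ containing $F^+$ in its interior, such that $(DH^+,F^+)$ is a regular self-sum of $(DH,F)$.
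\end{lem}

\begin{proof}
The spine of $H$ is a graph, so it is unknotted, and the complement of $H$ is a regular neighborhood of a wedge of $2$-spheres. By general position, we can isotope the core arc of the stabilization into $H$, keeping $F$ fixed. Let $H^+$ be the union of $H$ and a small $1$-handle in $S^4$. Drag a short piece of the arc to $\partial H$, along a path disjoint from $F$, and let it run once over this $1$-handle.

The double of the cocore of the $1$-handle is a $3$-sphere in $DH^+$ which meets $F^+$ in an unknotted circle. Cut along this sphere and cap off with two standard pairs $(B^4,B^2)$. We get $DH$, together with the surface obtained from $F$ by pushing out two fingers along the two halves of the arc. This surface is isotopic to $F$.
\end{proof}

The next lemma is the argument of Baykur and Sunukjian \cite{baykursunukjian}, applied to a locally flat surface and a smooth one. Compare also the unlinking sequences of \cite[Section 4]{jkk}.

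\begin{lem}\label{stablesmoothing}
Every surface-link $F\subset S^4$ can be stabilized so that it becomes isotopic to a smooth surface-link with smoothly unknotted components.
\end{lem}

\begin{proof}
Let $F_1$ be a component of $F$, and let $W$ be the complement of the other components. This is an open subset of $S^4$, so it is smooth. The class of a push-off of $F_1$ in $H_2(W-F_1)$ is represented by a connected smooth surface $F_1'$. The surfaces $F_1$ and $F_1'$ are disjoint and homologous in $W$, and they have trivial normal bundles. By duality and transversality, they cobound a compact oriented $3$-manifold in $W$. Let $V$ be the component of this $3$-manifold which contains $F_1$. If $V$ does not contain $F_1'$, we remove a small ball from $V$ and take its boundary as a new $F_1'$; this sphere is isotopic in $W$ to a smooth one.

A Heegaard surface of the cobordism $V$ is isotopic in $W$ both to an iterated stabilization of $F_1$ and to an iterated stabilization of $F_1'$. The latter is isotopic to a smooth surface, since the core arcs can be isotoped to smooth arcs. Thus we can make $F_1$ smooth by stabilizations and isotopies which do not move the other components. Repeat this for each component.

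Finally, a smooth oriented surface in $S^4$ becomes smoothly unknotted after stabilizations \cite{hosokawakawauchi}. The arcs needed for one component can be chosen to miss the others.
\end{proof}

\section{Covers branched along an unknotted surface}\label{seccover}

We now construct the surface-link of Theorem \ref{mainthm3}, together with the cover which detects it.

Let $M_0=S^1\times S^3$, and let $U\subset M_0$ be a smooth unknotted surface of genus eight which lies in a ball. Cut $M_0$ along a sphere $S=\mathrm{pt}\times S^3$ disjoint from this ball. We get a copy $C$ of $I\times S^3$, with boundary spheres $c^+$ and $c^-$. Let $D$ be the double cover of $C$ branched along $U$. It is $\sharp^8(S^2\times S^2)$ with four open balls removed. Denote the boundary spheres over $c^\pm$ by $a^\pm$ and $b^\pm$. The preimage $R\subset D$ of $U$ is null-homologous, since a $3$-dimensional handlebody bounded by $U$ lifts to $D$.

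Take copies $C_k$ and $D_k$ for $k\in\mathbb Z$, and make the identifications
\[
a_k^+=a_{k+1}^-,\qquad b_k^-=c_k^+,\qquad c_k^-=b_{k+1}^+
\]
so as to cover the regluing of $M_0$. The result is a branched cover $\rho:Y^\infty\to M_0$, with a deck transformation $\sigma$ which raises the index $k$ by one. The quotient $Y^\infty/\sigma$ has degree three over $M_0$.

If we use only the copies with $k\ge0$, then the two boundary spheres $a_0^-$ and $b_0^+$ are left over. Gluing them to each other gives a second branched cover $\rho:Y\to M_0$. Its end is modelled on $Y^\infty$.

Since $\sharp^8(S^2\times S^2)$ is homeomorphic to $P\sharp\overline P$, there is a $3$-sphere $\Sigma\subset D$ which splits $D$ into two pieces $D'$ and $D''$, where
\begin{itemize}
\item $D'$ is $P$ with four open balls removed, and has boundary $\Sigma\cup a^-\cup b^+\cup b^-$;
\item $D''$ is $\overline P$ with two open balls removed, and has boundary $\Sigma\cup a^+$.
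\end{itemize}
Put $G_k=D_k''\cup D_{k+1}'$. This is again homeomorphic to $\sharp^8(S^2\times S^2)$ with four open balls removed. Choose disjoint oriented spheres $A_1,\dots,A_8$ with trivial normal bundles in the interior of $G_0$, such that surgery on them turns $G_0$ into $S^4$ with four open balls removed. Write $A=A_1\cup\cdots\cup A_8$.

The spheres $\sigma^kA_i\subset G_k$ are pairwise disjoint, and we call them the \emph{marked spheres}. In $Y^\infty$ we mark them for all $k\in\mathbb Z$, and in $Y$ for all $k\ge0$. Surgery on the marked spheres turns $Y^\infty$ and $Y$ into graph sums as in Lemma \ref{graphlemma}. Indeed, the vertices correspond to the pieces $G_k$ and $C_k$, and in the case of $Y$ there is one more vertex $D_0'$, which carries $P$. As a spanning tree we take the edges whose necks are the spheres $\Sigma_k$ and $c_k^-$.

Next we describe the image $\rho(A)$. We use two local models in $\mathbb C^2$, with coordinates $(x,w)$, and in both of them we use the ball $B=\{|x|^2+|w|\le1\}$.
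\begin{itemize}
\item At a \emph{node}, $\rho(A)=\{xw=0\}$, and $U$ does not meet $B$.
\item At a \emph{tangency}, $\rho(A)=\{w=x^2\}$ and $U=\{w=0\}$. The preimage of $B$ in a copy of $D$ is the round unit ball, with $\rho(x,y)=(x,y^2)$, and $A$ meets one such preimage, in the line $\{x=y\}$.
\end{itemize}
Such a point is \emph{positive} if the chart can be chosen so that the complex orientations of $\mathbb C^2$ and of the two branches all agree with the given orientations. It is \emph{negative} if the chart can be chosen so that all three are opposite to the given ones. For a node this is the usual sign. For a tangency it is the sign of the intersection of $A$ with the copy of $R$.

\begin{lem}\label{generic}
After a small isotopy of $A$ in $G_0$, the union $U\cup\rho(A)$ is an embedded surface except for finitely many nodes and tangencies.
\end{lem}

\begin{proof}
The ramification surfaces which meet $G_0$ are $R_0$ and $R_1$. Make $A$ transverse to them with respect to their smooth normal bundles, so that near each intersection point $A$ is a normal fiber. Slide these fibers so that the intersection points have distinct images in $U$.

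Near an intersection point, choose smooth coordinates in which $\rho(x,y)=(x,y^2)$ and $A=\{x=0\}$. At a positive point we take the complex orientations to be the given ones. At a negative point we take them all to be opposite. Tilt $A$ so that it agrees with $\{x=y\}$ near the origin, and rescale. We get a tangency. No other part of $A$ projects near it, because $A$ meets the preimage of the tangency point only once.

Outside small disks around these points, $A$ is disjoint from the ramification locus, so $\rho|_A$ is a locally flat immersion. Build this part of $A$ from handles which are so small that $\rho$ embeds a neighborhood of each of them. Move the image of each handle in turn off the double points already present, and make it transverse to the image of the earlier part. Each of these small isotopies lifts to a neighborhood of the handle, so it is realized by an isotopy of $A$.
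\end{proof}

\begin{lem}\label{pairing}
The singular points of $U\cup\rho(A)$ can be divided into pairs of opposite sign, so that each pair consists either of two tangencies coming from the same set $A_i\cap R_\epsilon$, where $\epsilon\in\{0,1\}$, or of two nodes between the same components $\rho(A_i)$ and $\rho(A_j)$, where possibly $i=j$.
\end{lem}

\begin{proof}
We have $A_i\cdot R_\epsilon=0$, since $R_\epsilon$ is null-homologous. This pairs up the tangencies. For $i\ne j$, the signed number of nodes between $\rho(A_i)$ and $\rho(A_j)$ is zero, since $H_2(M_0)=0$.

It remains to count the self-intersections of $\rho(A_i)$. Its full preimage in $Y^\infty$ is a null-homologous locally finite cycle, which we write as $A_i+A_i^*$. Since $A_i\cdot A_i=0$, we get $A_i\cdot A_i^*=0$. Each node of $\rho(A_i)$ with itself contributes two points of its own sign to $A_i\cap A_i^*$. Each tangency of $\rho(A_i)$ contributes one point of its own sign, where $\{x=y\}$ meets $\{x=-y\}$. There are no other intersections. The tangencies cancel, so the nodes cancel as well.
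\end{proof}

For a pair $\{p,q\}$ as in Lemma \ref{pairing}, let $B_p$ and $B_q$ be the model balls. We take all of these balls small and disjoint. If the points are nodes between different components, we choose the charts so that each coordinate axis belongs to the same component at $p$ and at $q$. The identity map of the model reverses the orientations of the ambient space and of both branches, so it defines a self-sum. Performing all of these self-sums, we obtain an oriented surface-link
\[
F=U'\cup A_1'\cup\cdots\cup A_8'\ \subset\ M\cong\sharp^m(S^1\times S^3),
\]
where $U'$ comes from $U$ and $A_i'$ comes from $\rho(A_i)$. (For the removal of nodes from a branch surface in pairs without changing the base, see Iori and Piergallini \cite{ioripiergallini}. Changing the base makes the matter much simpler.)

We also allow any finite number of additional pairs $\{p,q\}$, consisting either of two nonsingular points of the same component or of two points in the complement of $U\cup\rho(A)$. The local model is then a complex line or the empty set, and the self-sum is regular. Every pair obtained from $(M,F)$ by regular self-sums arises in this way, because the balls used in such a sum can be isotoped away from the earlier necks. We use the notation $(M,F)$ for any of these pairs.

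We may assume that the balls $B_p$ are disjoint from $S$, and that their preimages are disjoint from the spheres $\Sigma_k$. To achieve this, move these $3$-spheres slightly off the centers of the balls, and then shrink the balls. Each component of $\rho^{-1}(B_p)$ is a ball. We call it \emph{marked} if it meets a marked sphere. As the marked spheres are embedded and disjoint, a marked ball meets their union in a single unknotted disk.

\begin{lem}\label{matching}
There are covers $\widehat Y\to M$ and $\widehat Y^\infty\to M$, branched along $U'$, which are obtained from $Y$ and $Y^\infty$ by self-sums at the components of the preimages of the balls $B_p$, such that:
\begin{enumerate}
\item each marked ball is summed with a marked ball on the same marked sphere, by a regular self-sum along that sphere, and each unmarked ball is summed with an unmarked ball;
\item $\sigma$ acts on $\widehat Y^\infty$ as a deck transformation, and the end of $\widehat Y$ is modelled on $\widehat Y^\infty$, compatibly with the maps to $M$.
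\end{enumerate}
\end{lem}

\begin{proof}
For each pair $\{p,q\}$, we have to match the components over $B_p$ with the components over $B_q$, and to glue matched components by a lift of the identity map of the model.

Suppose first that $p,q\in U$. Over each of the two balls there is one ramified component in every $D_k$ and one unramified component in every $C_k$. Match the components which lie in the same piece. If $p$ and $q$ are nonsingular, none of them is marked. If they are tangencies, they come from the same set $A_i\cap R_\epsilon$. So the two components in $D_{k+\epsilon}$ are marked together, both by the sphere $\sigma^kA_i$. We glue the ramified components by the identity map in the coordinates $(x,y)$, and this preserves the line $\{x=y\}$.

Now suppose that $p,q\notin U$. All components are then mapped homeomorphically. Let $s\le2$ be the number of branches in the model. Consider a branch which belongs to $\rho(A_i)$. For each marked sphere $\sigma^kA_i$, exactly one component over $B_p$ contains a disk of this sphere lying over this branch, and the same holds over $B_q$. Match these two components.

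In $Y^\infty$, the components over each ball form three $\sigma$-orbits, so the unmarked ones form $3-s\ge1$ orbits. Choose a $\sigma$-equivariant bijection between the unmarked components over $B_p$ and those over $B_q$. In $Y$, use the same bijection far out in the end. This leaves finitely many unmarked components over each ball unmatched. Composing the bijection with $\sigma^{\pm1}$ on one orbit changes the difference between these two finite numbers by $\pm1$. So we can arrange that they are equal, and then match the remaining components arbitrarily.
\end{proof}

\begin{rem}
The pieces $C_k$ are there only to make the last step of this proof possible. They supply an orbit of unmarked balls, along which a discrepancy near $k=0$ can be pushed to infinity. Note that we need no control over the lifts of $A_i'$ other than the marked ones. They may be noncompact.
\end{rem}

\section{Proof of the main theorems}

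\subsection{Proof of Theorem \ref{mainthm3}}
The plan is to lift a smooth structure to the cover $\widehat Y$, and to undo the handles on the marked spheres by Lemma \ref{filling}.

\begin{proof}[Proof of Theorem \ref{mainthm3}]
Let $(M,F)$ be any of the pairs constructed in Section \ref{seccover}, and suppose that $M$ has a smooth structure in which $F$ is smooth. Choose a smooth tubular neighborhood of $U'$. The smooth structure then lifts to the branched covers $\widehat Y$ and $\widehat Y^\infty$. It is $\sigma$-invariant on $\widehat Y^\infty$ and eventually periodic on $\widehat Y$.

By Lemma \ref{matching}(1), the self-sums turn each marked sphere $\sigma^kA_i$ into a closed surface $A_{i,k}$. This surface is a component of the preimage of $A_i'$, and the covering is a local diffeomorphism near it. Hence $A_{i,k}$ is smooth. Remove a smooth tubular neighborhood of each $A_{i,k}$, and glue in the product $S^1\times N$ given by Lemma \ref{filling}. The lemma applies to these neighborhoods by the uniqueness of tubular neighborhoods, and we may take the gluing maps to be diffeomorphisms. For $\widehat Y^\infty$ we make all choices in the compact quotient $\widehat Y^\infty/\sigma$. For $\widehat Y$ we make the same choices for all large $k$. We obtain smooth manifolds $Z$ and $Z^\infty$, such that the end of $Z$ is smoothly modelled on $Z^\infty$.

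By Lemma \ref{filling}, the manifold $Z$ is homeomorphic to the result of doing surgery on all the marked spheres in $Y$ and then forming the self-sums at the unmarked balls. The same holds for $Z^\infty$, and the two homeomorphisms can be chosen $\sigma$-equivariant and compatible near the end. We saw in Section \ref{seccover} that the surgeries give graph sums as in Lemma \ref{graphlemma}. The self-sums at the unmarked balls add a locally finite, eventually periodic family of edges to the graphs. They add no vertices, so the spanning trees remain spanning trees. Thus $Z$ is a graph sum as in Lemma \ref{graphlemma} with an eventually periodic smooth structure, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm2}}
We now move $F$ into $S^4$. The loops of $M$ will be recorded by Brunnian words in the meridians of a trivial link, and recovered in a finite cover. For $n=2$ these words lie in the normal closure of the commutator which defines the Bing doubles of \cite{jkk}.

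\begin{proof}[Proof of Theorem \ref{mainthm2}]
Let $(M,F)$ be as in Theorem \ref{mainthm3}, and write $M=DH$ for a handlebody $H$. The complement of $H$ is a neighborhood of a graph, so we may assume that $F$ lies in the interior of $H$. Embed $H$ smoothly in $S^4$. By Lemma \ref{stablesmoothing}, finitely many stabilizations make $F\subset S^4$ isotopic to a smooth surface-link with smoothly unknotted components. By Lemma \ref{tubeoverhandle}, we can enlarge $H$ at each stabilization so that the pair $(DH,F)$ changes by a regular self-sum. We keep the names $F$ and $H$ for the result. By Theorem \ref{mainthm3}, neither $(DH,F)$ nor any pair obtained from it by regular self-sums is smoothable.

Let $O=O_1\cup\cdots\cup O_n$ be a smooth trivial link of $2$-spheres. The group $\pi_1(S^4-O)$ is freely generated by meridians $x_1,\dots,x_n$. Let $\mathcal B$ be the intersection of the normal closures of the $x_j$. It is a normal subgroup of infinite index, and it contains the nontrivial element $[x_1,[x_2,\dots,[x_{n-1},x_n]\cdots]]$. So $\mathcal B$ is free of infinite rank, and there is an injective homomorphism $\theta:\pi_1(H)\to\mathcal B$. Any two embeddings of a graph in $S^4$ are smoothly isotopic. We can therefore move $H$, and $F$ with it, by a smooth isotopy of $S^4$, so that $H$ is disjoint from $O$ and its inclusion into $S^4-O$ induces $\theta$. Set $L_n=F\cup O$. Property (1) holds by construction.

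Deleting $O_j$ kills $x_j$, and hence kills $\mathcal B$. So $H$ is null-homotopic in the complement of $O-O_j$, and it can be isotoped there into a ball. Thus the components of $O-O_j$ bound disjoint $3$-balls in the complement of $F$. After an isotopy which makes $F$ smooth, we can shrink these spheres along their $3$-balls and make them smooth as well. This proves (2).

Suppose that $(S^4,L_n)$ is smoothable. Surgery on the smooth spheres $O_j$ gives a smoothing of the pair $(M_n,F)$, where $M_n=\sharp^n(S^1\times S^3)$ and $\pi_1(M_n)=\pi_1(S^4-O)$. By M. Hall's theorem \cite{hall}, the finitely generated subgroup $\theta(\pi_1(H))$ is a free factor of a subgroup of finite index. Let $\widetilde M\to M_n$ be the corresponding cover. The smoothing lifts to $\widetilde M$, and every component of the preimage of $F$ is smooth. The handlebody $H$ lifts homeomorphically to a handlebody $\widetilde H\subset\widetilde M$ which carries this free factor. Let $\widetilde F\subset\widetilde H$ be the lift of $F$, and discard the other lifts. Then $(\widetilde M,\widetilde F)$ is smoothable.

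We identify this pair using the standard smooth structure on $\widetilde M$, which is a connected sum of copies of $S^1\times S^3$. Attach $1$-handles to $\widetilde H$, inside $\widetilde M$, to get a handlebody $H'$ whose inclusion is an isomorphism on $\pi_1$. After edge slides, its spine is homotopic, hence isotopic, to a standard spine of $\widetilde M$. So the complement of $H'$ is a handlebody. Every diffeomorphism of the boundary of a handlebody extends over the handlebody \cite{laudenbachpoenaru}, and thus $(\widetilde M,H')\cong(DH',H')$. It follows that $(\widetilde M,\widetilde F)$ is obtained from $(DH,F)$ by regular self-sums at balls disjoint from $F$. Such a pair is not smoothable. This contradiction proves (3).
\end{proof}

\subsection{Proofs of Theorem \ref{mainthm1} and Corollary \ref{maincor}}

\begin{proof}[Proof of Theorem \ref{mainthm1}]
Take $L=L_2$. It has eleven components, and they are unknotted by Theorem \ref{mainthm2}(1). The pair $(S^4,L)$ is not smoothable by Theorem \ref{mainthm2}(3). If the exterior of $L$ had a smooth structure, we could glue in a smooth copy of $L\times D^2$ by a diffeomorphism isotopic to the given gluing map, and this would smooth the pair.
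\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Among the sublinks of $L_n$ which are not isotopic to smooth surface-links, choose one that is minimal under inclusion. All of its proper sublinks are isotopic to smooth ones. By Theorem \ref{mainthm2}(2), it contains every $O_j$, so it has at least $n$ components.
\end{proof}

\begin{rem}
The proof uses that $L$ is disconnected in two places. The components $U'$ and $A_i'$ play different roles in the cover, and the spheres $O_j$ supply the copies of $S^1\times S^3$ needed for the self-sums. We do not know whether there is a connected orientable example in $S^4$, or an example all of whose components are spheres.
\end{rem}

\begin{thebibliography}{HKK+21}

\bibitem[BKR26]{k3}
R. \.I. Baykur, R. C. Kirby, and D. Ruberman (eds.), \emph{K3: A new problem list in low-dimensional topology}, American Mathematical Society, 2026.

\bibitem[BS16]{baykursunukjian}
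R. \.I. Baykur and N. Sunukjian, \emph{Knotted surfaces in $4$-manifolds and stabilizations}, J. Topol. \textbf{9} (2016), 215--231.

\bibitem[Boy88]{boyle}
J. Boyle, \emph{Classifying $1$-handles attached to knotted surfaces}, Trans. Amer. Math. Soc. \textbf{306} (1988), 475--487.

\bibitem[CK08]{chakim}
J. C. Cha and T. Kim, \emph{Covering link calculus and iterated Bing doubles}, Geom. Topol. \textbf{12} (2008), 2173--2201.

\bibitem[CO93]{cochranorr}
T. D. Cochran and K. E. Orr, \emph{Not all links are concordant to boundary links}, Ann. of Math. (2) \textbf{138} (1993), 519--554.

\bibitem[CG26]{conwaygalvin}
A. Conway and D. Galvin, \emph{Non-smoothable surfaces in the $4$-sphere}, arXiv:2603.22202.

\bibitem[Fre82]{freedman}
M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[FQ90]{fq}
M. H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton Mathematical Series, vol. 39, Princeton University Press, 1990.

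\bibitem[FHMT07]{fhmt}
S. Friedl, I. Hambleton, P. Melvin, and P. Teichner, \emph{Non-smoothable four-manifolds with infinite cyclic fundamental group}, Int. Math. Res. Not. (2007), no. 11.

\bibitem[Hal49]{hall}
M. Hall, Jr., \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. \textbf{67} (1949), 421--432.

\bibitem[HKK+21]{hkkmps}
K. Hayden, A. Kjuchukova, S. Krishna, M. Miller, M. Powell, and N. Sunukjian, \emph{Brunnian exotic surface links in the $4$-ball}, arXiv:2106.13776.

\bibitem[HK79]{hosokawakawauchi}
F. Hosokawa and A. Kawauchi, \emph{Proposals for unknotted surfaces in four-spaces}, Osaka J. Math. \textbf{16} (1979), 233--248.

\bibitem[IP02]{ioripiergallini}
M. Iori and R. Piergallini, \emph{$4$-manifolds as covers of the $4$-sphere branched over non-singular surfaces}, Geom. Topol. \textbf{6} (2002), 393--401.

\bibitem[JKK21]{jkk}
H. Jung, S. Kang, and S. Kim, \emph{Stabilization and satellite construction of doubly slice links}, arXiv:2110.13634.

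\bibitem[Kug84]{kuga}
K. Kuga, \emph{Representing homology classes of $S^2\times S^2$}, Topology \textbf{23} (1984), 133--137.

\bibitem[LP72]{laudenbachpoenaru}
F. Laudenbach and V. Po\'enaru, \emph{A note on $4$-dimensional handlebodies}, Bull. Soc. Math. France \textbf{100} (1972), 337--344.

\bibitem[Rud84]{rudolph}
L. Rudolph, \emph{Some topologically locally-flat surfaces in the complex projective plane}, Comment. Math. Helv. \textbf{59} (1984), 592--599.

\bibitem[Tau87]{taubes}
C. H. Taubes, \emph{Gauge theory on asymptotically periodic $4$-manifolds}, J. Differential Geom. \textbf{25} (1987), 363--430.

\end{thebibliography}

\end{document}
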